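\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{{\mathbf R}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\XX}{{\mathbf X}}
\newcommand{\bcal}{{\mathcal B}}
\newcommand{\ccal}{{\mathcal C}}
\newcommand{\ecal}{{\mathcal E}}
\newcommand{\jcal}{{\mathcal J}}
\newcommand{\kcal}{{\mathcal K}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Mt}{\widetilde M}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title[The critical line in variable curvature]
{Dynamical zeta functions and the critical line in variable curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
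Let $h$ be the topological entropy of the geodesic flow of a closed orientable negatively curved manifold. We prove that, in every dimension and for almost every smooth metric in each conformal class:
\begin{itemize}
\item the weighted dynamical zeta functions and the Poincar\'e series have finitely many poles in $\Re s\ge h/2+\eps$, and grow there more slowly than any power of $|\Im s|$;
\item closed geodesics and lattice points are counted by finitely many main terms, with an error $O(e^{(h/2+\eps)T})$.
\end{itemize}
For closed geodesics we show that the exponent $h/2$ cannot be lowered. On a hyperbolic surface the line $\Re s=h/2$ comes from the spectrum of the Laplacian. Here it comes from cancellation between different geodesics.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction, statement of results.}

This article is about the position of the poles of dynamical zeta functions when no correspondence with the Laplacian is available to locate them.

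We first fix notation. Let $(M,g)$ be a closed connected orientable manifold of dimension $n\ge2$ and negative sectional curvature. We write $M=\Gamma\backslash\Mt$, and $d$ for the distance on $\Mt$. The geodesic flow on $Y=SM$ is denoted $\varphi_t$, and its topological entropy $h$. An oriented closed geodesic $c$ has length $\ell_c$ and runs over a primitive one $c^\#$. For $a\in C^\infty(Y)$, $x,y\in\Mt$ and $\Re s>h$, put
\begin{equation}\label{ZDEF}
Z(s;a)=\sum_c e^{-s\ell_c}\int_{c^\#}a,\qquad
Z(s;x,y)=\sum_{\gamma\in\Gamma}e^{-s\,d(x,\gamma y)} .
\end{equation}
Thus $Z(s;1)=-\zeta'(s)/\zeta(s)$, where $\zeta(s)=\prod_{c=c^\#}(1-e^{-s\ell_c})^{-1}$ is the Ruelle zeta function. All these functions are known to continue meromorphically \cite{GLP,DZ,SW,DR}.

On a hyperbolic surface $h=1$. Anantharaman and Zelditch \cite{AZ} showed, for analytic $a$, that the non-real poles of $Z(s;a)$ in $\Re s>0$ lie on the line $\Re s=\frac12$. They identified the residues with Patterson--Sullivan distributions, and these asymptotically with the Wigner distributions of eigenfunctions. They also observed that the classical half of this picture makes sense in variable curvature, while the link with eigenfunctions does not. This leaves two questions. Does the critical line survive without the Laplacian? And how much cancellation is there among the residues? The second question governs the error term in the prime geodesic theorem, and it is open even in constant curvature.

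We answer both for almost every metric. Let $g_0$ be any smooth metric on $M$, and $(e_j)_{j\ge1}$ a real orthonormal basis of its Laplace eigenfunctions, in increasing order of eigenvalue. Choose numbers $\beta_j>0$ with
\begin{equation}\label{BETA}
\beta_j=O(j^{-N})\ \text{ for all }N,\qquad \log(1/\beta_j)=O(j^{\kappa})\ \text{ for all }\kappa>0;
\end{equation}
for instance $\beta_j=e^{-(\log j)^2}$. With independent standard Gaussians $\omega_j$, set
\begin{equation}\label{RANDOM}
g=e^{2u}g_0,\qquad u=\sum_j\beta_j\omega_je_j .
\end{equation}
The law of $u$ is a probability measure of full support on $C^\infty(M)$. By \emph{almost every negatively curved metric} we mean almost every $u$ for which $g$ has negative curvature. In particular the metrics in the theorems below are $C^\infty$-dense among all negatively curved metrics. We identify all the unit tangent bundles with the bundle $Y$ of tangent half-lines.

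Our first result is an asymptotic Riemann hypothesis, together with a bound of Lindel\"of type.

\begin{thm}\label{main1}
For almost every negatively curved metric the following holds. Let $Z(s)$ be any of the series \eqref{ZDEF}, and let $\eps>0$. Then $Z$ has only finitely many poles in $\Re s\ge h/2+\eps$, and in this half-plane
$$Z(s)=O(|\Im s|^{\eps})\qquad\text{as }|\Im s|\to\infty .$$
\end{thm}

The Laurent coefficients of $Z(s;a)$ at these poles are flow-invariant distributions in $a$. They take the place of the Patterson--Sullivan distributions of the small eigenvalues of a hyperbolic surface. They supply all the main terms in the next theorem.

\begin{thm}\label{main2}
For almost every negatively curved metric and every $\eps>0$:

\noindent{\bf (i)} The number of primitive closed geodesics of length at most $T$ is
$$\sum_j m_j\int_1^T\frac{e^{s_jt}}{t}\,dt+O\big(e^{(h/2+\eps)T}\big).$$
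Here $s_j$ runs over the finitely many poles and zeros of $\zeta$ in $\Re s>h/2+\eps$, and $m_j$ is the order of $s_j$ as a pole.

\noindent{\bf (ii)} For all $a\in C^\infty(Y)$ and all $x,y\in\Mt$,
\begin{align*}
\sum_{\ell_c\le T}\int_{c^\#}a&=\sum_{\Re s>h/2+\eps}\operatorname{Res}\frac{Z(s;a)e^{sT}}{s}+O\big(e^{(h/2+\eps)T}\big),\\
\#\{\gamma:d(x,\gamma y)\le T\}&=\sum_{\Re s>h/2+\eps}\operatorname{Res}\frac{Z(s;x,y)e^{sT}}{s}+O\big(e^{(h/2+\eps)T}\big).
\end{align*}
\end{thm}

The line $\Re s=h/2$ is the true threshold:

\begin{thm}\label{main3}
For almost every negatively curved metric there is no $\vartheta<h/2$ such that $\sum_{\ell_c\le T}\ell_{c^\#}$ equals a finite sum $\sum_jp_j(T)e^{s_jT}$, with polynomials $p_j$, up to an error $O(e^{\vartheta T})$.
\end{thm}

Theorem \ref{main1} rests on a statement about Ruelle resonances. Let $\XX$ be the Lie derivative along the flow, acting on differential forms on $Y$, and let $R(s)=(s-\XX)^{-1}$ be the meromorphic continuation of $\int_0^\infty e^{-st}\varphi_t^*\,dt$. Let $J^u>0$ be the infinitesimal unstable Jacobian, and $P$ the topological pressure.

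\begin{thm}\label{main4}
For almost every negatively curved metric and every $\eps>0$:

\noindent{\bf (i)} $R(s)$ has finitely many poles in $\Re s\ge h/2+\eps$. For some $N$ and all large $|\Im s|$ in this half-plane, $\|R(s)\|_{H^N\to H^{-N}}\le|s|^N$.

\noindent{\bf (ii)} On functions, the same holds with $\frac12P(-2J^u)$ in place of $h/2$.
\end{thm}

Let us compare with what was known. The leading terms in Theorem \ref{main2} are due to Margulis \cite{Ma}. An error $O(e^{(h-\delta)T})$ for closed geodesics, with a small $\delta>0$, comes from Dolgopyat's method \cite{Do}; see Pollicott--Sharp \cite{PS} for surfaces and \cite{GLP,St} for higher dimensions. On a general compact hyperbolic surface, the classical exponents are $3/4$ for closed geodesics and $2/3$ for lattice points \cite{Iw}. In both problems $1/2$ is conjectured, and the improvements for arithmetic groups, such as \cite{SY}, do not reach it. For weighted sums on hyperbolic surfaces, see Jung--Park--Zenz \cite{JPZ}. The closest result of generic type that we know is Tsujii's prime orbit theorem for generic expanding semiflows \cite{Ts2}, where the exponent is at least $3h/4$. We know of no closed negatively curved manifold for which the exponent $h/2+\eps$ had been established.

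For every contact Anosov flow, Tsujii \cite{Ts1} bounded the real parts of the high resonances on functions by $-\frac12\min_\mu\int J^ud\mu$, the minimum being over invariant probability measures; see also \cite{FT}. By Ruelle's inequality $\frac12P(-2J^u)$ is at most this number, and it is smaller unless $J^u$ is cohomologous to a constant. Thresholds equal to half the pressure of twice the potential were conjectured, for open systems, by Jakobson--Naud \cite{JN} and Faure--Weich \cite{FW}.

The proofs have two steps. At frequency $\La$, we first show that sums over geodesics of length $K\log\La$ have square-root cancellation, for $K$ arbitrarily large. This is a form of the diagonal approximation of Berry \cite{Be}. Two geodesics can be decorrelated by a small bump in the conformal factor, unless they have nearly the same image, like the orbit pairs of Sieber--Richter \cite{SR}; and such pairs are few. Random perturbations have been applied to periodic orbit sums and spectral statistics in \cite{Go,Moy}. Short sums over closed geodesics cannot by themselves exclude poles, since many evenly spaced poles would cancel in them. So we apply the first step to all the matrix elements of $\varphi_t^*$ up to a polynomial frequency. This costs a power of $\La$ which does not depend on $K$. In the second step, the absorbing operator of Dyatlov--Zworski \cite{DZ} and the three circles theorem turn these finite-time bounds into a region without resonances.

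These are statements about almost every metric. They do not cover the locally symmetric metrics themselves, and we make no claim about individual eigenfunctions of the Laplacian.

\section{\label{BACKGROUND}Background}

\subsection{Geodesics and their variations}

A \emph{class} $c$ is either a nontrivial free homotopy class of loops, or a homotopy class of paths between two given points. For a negatively curved metric $e^{2u}g_0$ it contains a unique geodesic, of length $\ell_c(u)$. The curvature will lie in $[-b^2,-b^{-2}]$ for some $b\ge2$.

\begin{lem}\label{VAR}
For every $J$ there is $m$ with the following property. Let $u$ range over a bounded subset of $C^m$, with curvature in $[-b^2,-b^{-2}]$, and let $\|\psi\|_{C^m}\le1$. For the metrics $e^{2(u+\tau\psi)}g_0$ we have, at $\tau=0$ and with uniform constants:
\begin{enumerate}
\item[(i)] Where $d\ge1$, the derivatives of order $\le J$ of $(\tau,x,y)\mapsto d(x,y)$ are bounded by $Cd^C$.
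\item[(ii)] For a closed class, the $\tau$-derivatives of order $\le J$ of $\int_{c^\#}a$ are bounded by $C(1+\ell_c)^C\|a\|_{C^J}$.
\item[(iii)] The $\tau$-variation field of the geodesic in a closed class, or in a class of arcs of length $\ge1$, is bounded by $C(1+\ell_c)^2$. Its normal part, and the derivative of its normal part, are bounded by $C$.
\item[(iv)] We have $\partial_\tau\ell_c=\int_c\psi$. If $c(t)$ is the unit speed geodesic from $x$ to $y$, then
$$|\nabla_x\partial_\tau d(x,y)|\le|\psi(x)|+\int_0^{d}|\nabla\psi(c(t))|\,e^{-t/b}\,dt .$$
\end{enumerate}
\end{lem}

\begin{proof}
Parametrize the nearby geodesics affinely by the fixed interval $[0,\ell]$, where $\ell$ is the unperturbed length. In the closed case, require the initial point to lie on the exponential image of a normal hyperplane. By nondegeneracy the geodesics depend smoothly on the parameters.

Differentiate the geodesic equation covariantly in the parameters. Each iterated variation field $V$ satisfies
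$$V''+\mathrm{Rm}(V,\dot c)\dot c=W,$$
where $W$ is a universal polynomial in the variation fields of lower order, their first derivatives along $c$, and derivatives of the curvature and of $\psi$. The normal part satisfies $|V^\perp|''\ge b^{-2}|V^\perp|-|W|$. By the maximum principle it is bounded by $b^2\sup|W|$, plus its boundary values in the case of arcs. The tangential part is bounded by $\ell^2\sup|W|$ plus its boundary values, and these are prescribed or determined by lower order fields. The equation then bounds $V'$. Induction on the order gives (i)--(iii).

The first formula in (iv) is the first variation of length.  If $x$ moves along $c$, the derivative of $\int_c\psi$ is $-\psi(x)$. If $x$ moves normally at unit speed, it is $\int\langle\nabla\psi,V\rangle\,dt$, where $V$ is a normal Jacobi field with $|V(0)|=1$ and $V(d)=0$. Comparison gives $|V(t)|\le e^{-t/b}$.
\end{proof}

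\subsection{The flow in terms of endpoints}

Let $v_-(x,y)$ and $v_+(x,y)$ be the initial and final directions of the geodesic from $x$ to $y$. They are the directions of $-\nabla_xd$ and $\nabla_yd$. The map $(x,y)\mapsto(v_-,d)$ is a diffeomorphism from $\Mt\times\Mt$ minus the diagonal onto $S\Mt\times(0,\infty)$. Let $D$ be a bounded fundamental domain and $\Phi(v,t)=(t,v,\varphi_tv)$. For a $2n$-form $\Theta$ on $\R\times Y\times Y$ we get, with a universal sign,
\begin{equation}\label{ENDPOINTS}
\int_{Y\times(0,\infty)}\Phi^*\Theta=\pm\int_{D\times D}\sum_{\gamma\in\Gamma}\big((d,v_-,v_+)^*\Theta\big)(x,\gamma y).
\end{equation}
For $d\ge1$ the Hessian of $d$ is bounded. Hence each term on the right is at most $C\sup|\Theta|$, however long the geodesic is.

The Jacobian of $(x,y)\mapsto(v_-,d)$ is the inverse of the volume density of geodesic spheres. For $d\geq 1$, comparison of solutions of the Riccati equation shows that it is within a constant factor of
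$$\jcal(x,y)=\exp\Big(-\int_0^dJ^u(\varphi_tv_-)\,dt\Big).$$
The abscissae of convergence of $\sum_\gamma e^{-sd(x,\gamma y)}$ and of $\sum_\gamma\jcal(x,\gamma y)^2e^{-sd(x,\gamma y)}$ are $h$ and $P(-2J^u)$ respectively \cite{PPS}.

\subsection{Ruelle resonances}

Fix a metric on $Y$, independent of $u$, with nonnegative Hodge Laplacian $\Delta_Y$. Fix also $q\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[0,\frac12]$. For small $\hbar>0$, let
$$B=\hbar^{-1/2}q(\hbar^2\Delta_Y).$$
This is a smoothing operator of finite rank. We use the following form of \cite[Propositions 3.1, 3.2 and 3.4]{DZ}, with absorbing operator $\hbar B^2$.

\begin{thm}\label{DZTHM}
Fix a smooth Anosov flow on $Y$ and $C_0>0$. There are $N_0$ and a Hilbert space of forms $H^{N_0}\subset\mathcal H\subset H^{-N_0}$ on which $R(s)$ is meromorphic for $\Re s>-C_0$. For large $\Re s$ it is bounded and given by the Laplace integral. For small $\hbar$, the inverse
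$$R_B(s)=(s-\XX+B^2)^{-1}$$
exists on $\mathcal H$ and is holomorphic in the region $-C_0\le\Re s\le\hbar^{-1}$, $|\Im s|\le\hbar^{-2/3}$. There $\|R_B(s)\|_{H^{N_0}\to H^{-N_0}}\le C\hbar^{-N_0}$.
\end{thm}

\section{\label{SHORT}Sums over geodesics of logarithmic length}

\subsection{Localization}\label{LOC}

Parameters will be chosen in the following order. First come $b,K,k,N$ and a small $\eta>0$. Then $J$ is taken large, and $m$ is given by Lemma \ref{VAR} for $J+2$. Then we choose a ball $\bcal$ as below, and then $A\ge3$. Finally $\La$ tends to infinity through powers of $2$. Multiplicative constants may depend on everything except $\La$.

Let $u_*$ be smooth, with curvature in $(-b^2,-b^{-2})$ and entropy $h_*$. Let $\bcal$ be a $C^m$-ball around $u_*$. We take it so small that for all $u\in3\bcal$ the curvature stays in this interval, $|h-h_*|\le\eta$, and
\begin{equation}\label{NU}
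\#\{c:\ell_c(u)\le T+2\}\le\nu_T:=Ce^{(h_*+\eta)T}.
\end{equation}
Here $c$ runs over closed classes, or over arcs with given endpoints. This is possible because lengths change by a factor close to $1$. Countably many such balls cover the set of $u$ with curvature in $(-b^2,-b^{-2})$. So it suffices to prove almost sure statements on one of them.

For each $\La$, realize the random function as
$$u=u'+\La^{-1/2}u'',$$
where $u''$ and $(1-\La^{-1})^{-1/2}u'$ are independent copies of the series \eqref{RANDOM}. The event $\ecal=\{\|u''\|_{C^m}\le\La^{1/4}\}$ has probability $1-O(\La^{-\infty})$. On this event, $u\in\bcal$ implies $u'\in2\bcal$. We fix $u'\in2\bcal$ and write
$$\E'F=\E_{u''}[\mathbf 1_\ecal F].$$
All estimates will be uniform in $u'$. Suppose that an event concerning $u$ has $\E'$-probability $O(\La^{-\delta})$ for some $\delta>0$. Then, by the Borel--Cantelli lemma, almost every $u\in\bcal$ avoids it for all large $\La$.

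By Lemma \ref{VAR}(iii), on $\ecal$ the geodesics of length $O(\log\La)$ for $u$ and for $u'$ are within $\La^{-1/5}$ of each other.

\subsection{Bump functions}

Put $\varrho=(\log\La)^{-A}$ and $r=\varrho/\log\La$. Let $p_t$ be the heat kernel of $g_0$, and for $z\in M$ let $\psi_z=r^np_{r^2}(z,\cdot)$. Balls and neighbourhoods in $M$ refer to $g_0$. The standard heat kernel bounds give
\begin{equation}\label{BUMP}
\begin{gathered}
\psi_z\ge0,\qquad\psi_z\ge1/C\ \text{ on }B(z,r),\qquad\|\psi_z\|_{C^m}\le r^{-C},\\
|\psi_z|+|\nabla\psi_z|=O(\La^{-\infty})\ \text{ outside }B(z,\varrho/2).
\end{gathered}
\end{equation}
The Cameron--Martin norm is $\|\psi\|_{CM}^2=\sum_j\beta_j^{-2}\langle\psi,e_j\rangle^2$. It dominates the $C^m$ norm. By Weyl's law and \eqref{BETA}, with $\kappa$ small in terms of $A$ and $n$,
\begin{equation}\label{CM}
\|\psi_z\|_{CM}^2\le C\sum_jj^C\exp\big(Cj^\kappa-r^2j^{2/n}/C\big)\le\exp\big(C\sqrt{\log\La}\big)=\La^{o(1)}.
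\end{equation}

\subsection{Linked geodesics}

Let $\ccal$ be a set of classes with $1\le\ell_c(u')\le K\log\La+2$. They are either all closed, or all arcs with the same endpoints. In this subsection each class is represented by its geodesic for $u'$.

We work in one of two situations. In the situation \emph{with ends}, which concerns arcs only, the ends of $c$ are its initial and final segments of length $\min(\ell_c,2b\log\La)$. In the situation \emph{without ends}, the ends are empty.

\begin{defn}
Two $k$-tuples $\bc,\bc'\in\ccal^k$ are \emph{linked} if every point of $M$ on a geodesic of either tuple is within distance $\varrho$ of a geodesic of the other tuple, or of an end of one of the $2k$ geodesics.
\end{defn}

\begin{lem}\label{COUNT}
For large $\La$, each tuple is linked to at most $\La^{k\theta}$ tuples. Here $\theta=3bK/A$ without ends, and $\theta=3bK/A+2n(2b^2+1)$ with ends.
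\end{lem}

\begin{proof}
Fix $\delta_0>0$ much smaller than $1$ and than the injectivity radius. Let $S$ be a union of $p=O(\log\La)$ geodesic segments of length $\delta_0$. We first count the $c\in\ccal$ contained in the $2\varrho$-neighbourhood of $S$.

Consider a piece of $c$ of length $\delta_0$. One of the $p$ segments is $2\varrho$-close to it for a set of times of measure at least $\delta_0/p$, hence at two times $\delta_0/p$ or more apart. So the tangent vectors of the piece are within $Cp\varrho$ of the set $S^\sharp\subset Y$ of tangent vectors to the segments of $S$, taken with both orientations and prolonged by $2\delta_0$ on each side. The set $S^\sharp$ consists of $2p$ short pieces of orbits. Choose a $\delta_0$-net along them, with $O(p)$ points.

Let $L=\log(1/\varrho)/(2b)$. Since $\|d\varphi_t\|\le Ce^{b|t|}$, a distance $Cp\varrho$ grows in time $L$ to at most $Cp\varrho^{1/2}=o(1)$. Thus on each interval $[iL,(i+1)L]$ the geodesic $c$ stays within $2\delta_0$ of the geodesic issued from a point of the net. These net points, together with the length of $c$ to within $\delta_0$, determine the class of $c$, because uniformly close curves are homotopic. The number of classes is therefore at most
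$$C\log\La\cdot(Cp)^{(K\log\La+2)/L+1}=\La^{2bK/A+o(1)}.$$

Without ends, apply this with $S$ the union of the geodesics of $\bc$. With ends, first specify the initial and final directions of each member of $\bc'$ to within $\La^{-2b^2-1}$. There are $O(\La^{2k(n-1)(2b^2+1)})$ choices, and each choice determines the ends of $\bc'$ to within $O(\La^{-1})$. Add these approximate ends to $S$ and argue as before.
\end{proof}

\subsection{Geodesics which are not linked}

\begin{defn}
Functions $f_c(u)$, $c\in\ccal$, are \emph{admissible amplitudes} if
$$\big|\partial_\tau^jf_c(u+\tau\psi_z)|_{\tau=0}\big|\le C\La^{4j/5}\qquad(0\le j\le J)$$
whenever $\|u-u'\|_{C^m}\le\La^{-1/4}$ and $z$ is at distance at least $\varrho$ from the ends of $c$.
\end{defn}

\begin{lem}\label{DEPHASE}
Let $f_c$ be admissible amplitudes and $\lambda_i,\lambda_i'\in[\La^{0.99},\La]$. If $\bc$ and $\bc'$ are not linked, then
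$$\E'\prod_{i=1}^kf_{c_i}\overline{f_{c_i'}}\;e^{-i\lambda_i\ell_{c_i}+i\lambda_i'\ell_{c_i'}}=O(\La^{-J/10}).$$
\end{lem}

\begin{proof}
By symmetry we may assume that some point $z$ of $\bc'$ is at distance at least $\varrho$ from $\bc$ and from all the ends. Write
$$u''=u^\perp+\omega\,\psi_z/\|\psi_z\|_{CM},$$
where $\omega$ is a standard Gaussian independent of $u^\perp$. With an error $O(\La^{-\infty})$ we replace $\mathbf 1_\ecal$ by $\chi(\La^{-1/8}\omega)$ times the indicator function of $\{\|u^\perp\|_{C^m}\le\frac12\La^{1/4}\}$. Here $\chi$ is a smooth compactly supported function equal to $1$ near $0$. The new weight is supported in $\ecal$.

Fix $u^\perp$. Then $u=u'+\La^{-1/2}u^\perp+\tau\psi_z$, and by \eqref{CM} the variable $\tau$ is Gaussian with standard deviation $\La^{-1/2+o(1)}$. We are left with a one-dimensional integral $\int e^{iS(\tau)}G(\tau)\,d\tau$, with phase
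$$S=\sum_i\lambda'_i\ell_{c_i'}-\sum_i\lambda_i\ell_{c_i}$$
and a compactly supported amplitude satisfying $\|G^{(j)}\|_{L^1}\le C\La^{4j/5}$ for $j\le J$.

By Lemma \ref{VAR}(iv) and \eqref{BUMP}, the geodesics of $\bc$ contribute $O(\La^{-\infty})$ to $S'$. Those of $\bc'$ contribute nonnegatively, and one of them passes within $\La^{-1/5}$ of $z$. Hence $S'\ge\La^{0.99}r/C$ on the support of $G$. Lemma \ref{VAR} also gives $|S^{(j)}|\le\La^{1+o(1)}$ for $j\le J+1$. Each integration by parts therefore gains a factor $\La^{-0.19+o(1)}$, and we integrate by parts $J$ times.
\end{proof}

\begin{prop}\label{MOMENT}
Let $f_c$ be admissible amplitudes with $|f_c|\le B_c$ on $\ecal$. If $J$ is large in terms of $n,b,K,k,N$, then for large $\La$ and $\La^{0.99}\le\lambda\le\La$,
$$\E'\Big|\sum_{c\in\ccal}f_ce^{-i\lambda\ell_c}\Big|^{2k}\le\La^{k\theta}\Big(\sum_{c\in\ccal}B_c^2\Big)^k+\La^{-N}.$$
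\end{prop}

\begin{proof}
Expand the power. Since $h_*\le(n-1)b$, there are $O(\La^{2knbK})$ pairs of tuples. By Lemma \ref{DEPHASE}, those which are not linked contribute at most $\La^{-N}$. For linked pairs, write $B_\bc=\prod_iB_{c_i}$, use $B_\bc B_{\bc'}\le\frac12(B_\bc^2+B_{\bc'}^2)$, and apply Lemma \ref{COUNT}.
\end{proof}

\subsection{The first terms of the zeta functions}

Fix a smooth function $w$, positive on $(-1,1)$ and zero elsewhere, with $\sum_{T\in\mathbf Z}w(t-T)=1$. Let $Z$ be one of the series \eqref{ZDEF}. For an integer $T\ge0$, let $Z_T$ be the sum obtained by inserting the factor $w(\ell-T)$ in each term of length $\ell$.

\begin{prop}\label{FIRSTTERMS}
For almost every negatively curved metric the following holds. For every series $Z$ in \eqref{ZDEF}, all $\eps,K>0$ and all large $\La$,
$$|Z_T(\sigma+i\lambda)|\le C\La^{\eps}e^{(h/2-\sigma)T}$$
whenever $T\le K\log\La$, $0\le\sigma\le K$ and $\La/8\le\lambda\le\La$.
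\end{prop}

\begin{proof}
The terms $T\le2$ are bounded. For $T\ge3$ we work without ends, and $\ccal$ consists of the classes with $|\ell_c(u')-T|\le2$. By Lemma \ref{VAR}, the amplitudes
$$w(\ell_c-T)e^{-\sigma(\ell_c-T)}\quad\text{and}\quad
\frac{w(\ell_c-T)e^{-\sigma(\ell_c-T)}}{T\|a\|_{C^J}}\int_{c^\#}a$$
are admissible: their derivatives are bounded by powers of $\log\La$. Take $\eta K$ and $\theta$ smaller than $\eps/10$. By Proposition \ref{MOMENT}, \eqref{NU} and Markov's inequality, for given parameters the asserted bound fails with $\E'$-probability $O(\La^{-\eps k})$. Here $C=1$ for arcs and $C=\|a\|_{C^J}$ for closed geodesics.

Apply this to every $T$, to the first $\La$ Laplace eigenfunctions $a_i$ of $Y$, and to a grid of values of $(\sigma,\lambda,x,y)$ of mesh $\La^{-C'}$. The sums are Lipschitz in these variables, with a constant polynomial in $\La$. So for some $C'=C'(n,b,K)$ the bound extends from the grid to all values. The number of events is a power of $\La$ independent of $k$. Taking $k$ large, we conclude by the Borel--Cantelli lemma.

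Finally expand a general $a\in C^\infty(Y)$ in the $a_i$. Its coefficients decay rapidly, while $\|a_i\|_{C^J}$ grows polynomially. The terms $i\le\La$ add up to the required bound, and the others contribute $O(\La^{-\infty})$ trivially.
\end{proof}

\section{Ruelle resonances: Proof of Theorem \ref{main4}}

We treat both parts together. In case (i) put $\sigma_0=h/2$. In case (ii) put $\sigma_0=\frac12P(-2J^u)$ and restrict all operators to functions. We take $\hbar=\La^{-3/2}$ in Theorem \ref{DZTHM}, and truncate the Laplace integral for $BR(s)B$:
$$F_K(s)=\sum_{0\le T\le K\log\La}\int_0^\infty w(t-T)e^{-st}B\varphi_t^*B\,dt .$$
This is an entire function with values in matrices.

\subsection{Matrix elements of the flow}

\begin{prop}\label{MATRIX}
There is an exponent $C_1$, depending only on $n$ and $b$, with the following property. For almost every metric with curvature in $(-b^2,-b^{-2})$, all $\eps>0$, all large $K$ and all large $\La$, we have $\|F_K(s)\|\le\La^{C_1}$ on the rectangle
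$$\sigma_0+\eps\le\Re s\le K-1,\qquad\La/8+1\le\Im s\le\La-1 .$$
\end{prop}

The point is that $C_1$ does not depend on $K$.

\begin{proof}
Let $\phi,\phi'$ be members of a real orthonormal basis of eigenforms of $\Delta_Y$, of the same degree and with eigenvalues at most $\hbar^{-2}$. There are at most $\La^{C_2}$ such forms, and $\|\phi\|_{C^j}\le C\La^{C_2+3j/2}$, where $C_2=C_2(n)$. The terms $T\le2$ in $F_K$ have norm $O(\hbar^{-1})$. For $T\ge3$, \eqref{ENDPOINTS} gives
\begin{multline*}
\int w(t-T)e^{-(\sigma+i\lambda)t}\langle\varphi_t^*\phi,\phi'\rangle\,dt\\
=\pm\La^{2C_2}e^{-\sigma T}\int_{D\times D}\sum_cf_ce^{-i\lambda\ell_c}\,dx\,dy .
\end{multline*}
Here $c$ is the arc from $x$ to $\gamma y$, the measure $dx\,dy$ is that of $g_0$, and $f_c$ is the density of the $2n$-form
$$\La^{-2C_2}w(\ell_c-T)e^{-\sigma(\ell_c-T)}\;d\ell_c\wedge v_+^*\phi\wedge v_-^*(*\phi').$$

We claim that for fixed $(x,y)$ these amplitudes are admissible with ends. Let $z$ be at distance at least $\varrho$ from the ends of $c$, and vary $u$ in the direction $\psi_z$. By Lemma \ref{VAR}(i), the $\tau$-derivatives of $\ell_c$, of $v_\pm$ and of their differentials are $\La^{o(1)}$. By Lemma \ref{VAR}(iv) and \eqref{BUMP}, we have in addition
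$$|\partial_\tau v_\pm|\le O(\La^{-\infty})+\La^{o(1)}e^{-2\log\La}\le\La^{-1}.$$
In the chain rule, each derivative falling on $\phi$ or $\phi'$ costs $\La^{3/2}$ and comes with a factor $\partial_\tau^iv_\pm$. The product is at most $\La^{1/2}$ if $i=1$, and at most $\La^{3/2+o(1)}\le\La^{4i/5}$ if $i\ge2$. This proves the claim.

Let $\sigma_*$ be the value of $\sigma_0$ at $u_*$, and take $\eta=\eps/4$. If $\bcal$ is small enough, then
\begin{equation}\label{WEIGHTS}
|\sigma_0-\sigma_*|\le\eta\ \text{ on }3\bcal,\qquad\sum_c\sup_{3\bcal}|f_c|^2\le Ce^{2(\sigma_*+\eta)T}.
\end{equation}
In case (i), $f_c$ is bounded and this follows as in \eqref{NU}. In case (ii), $*\phi'$ is a top-degree form, so $|f_c|\le C\jcal(x,\gamma y)$. The function $J^u$ depends continuously on the metric and on the point. By Lemma \ref{VAR}(iii), corresponding geodesics of nearby metrics are uniformly $C^1$-close as curves. So on $3\bcal$ both $\ell_c$ and $\log\jcal$ vary by an arbitrarily small multiple of $\ell_c$. Then \eqref{WEIGHTS} follows from the description of the pressure as an abscissa of convergence.

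Apply Proposition \ref{MOMENT} with ends, with $k=1$, $N=2K^2$ and $A\ge3bK$. Use the Cauchy--Schwarz inequality in $(x,y)$, and sum over $T,\phi,\phi'$. For $K\geq|\sigma_*|$ we obtain
$$\E'\|F_K(s)\|_{HS}^2\le\La^{C_3},\qquad C_3=C_3(n,b),$$
for $\sigma_*+2\eta\le\Re s\le K$ and $\La/8\le\Im s\le\La$. By Markov's inequality, the integral of $\|F_K\|_{HS}^2$ over this rectangle is at most $\La^{C_3+2}$, except with $\E'$-probability $O(\La^{-1})$. The mean value inequality then bounds $F_K$ on the smaller rectangle of the statement.
\end{proof}

\subsection{Completion of Proof of Theorem \ref{main4}}

Fix a metric for which Proposition \ref{MATRIX} holds, and a small $\eps>0$. The rest of the argument is deterministic. Apply Theorem \ref{DZTHM} with $C_0>|\sigma_0|$, and put $G(s)=BR_B(s)B$. Then $\|G(s)\|\le\La^{C_4}$, where $C_4$ depends only on the metric. For large $\Re s$, the resolvent identity gives
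\begin{gather}
(1-G(s))(1+BR(s)B)=1,\label{RES1}\\
R(s)=R_B(s)+R_B(s)B(1-G(s))^{-1}BR_B(s).\label{RES2}
\end{gather}
Choose $\sigma_1>h+3$ such that $\|\varphi_t^*\|_{L^2\to L^2}\le Ce^{(\sigma_1-3)t}$, and such that $R(s)$ is bounded and given by the Laplace integral for $\Re s\ge\sigma_1-1$. Let $\lambda\in[\La/4,\La/2]$. We consider the holomorphic matrix function
$$H(s)=(1-G(s))(1+F_K(s))-1$$
on discs centred at $\sigma_1+i\lambda$.

On the disc of radius $\sigma_1-\sigma_0-\eps$, Proposition \ref{MATRIX} gives $\|H\|\le C\La^{C_1+C_4}$ if $K$ is large. On the disc of radius $1$, the tail of the Laplace integral is small: $\|BRB-F_K\|\le C\La^{3/2-K}$. By \eqref{RES1} we then have $\|H\|\le C\La^{C_4+3/2-K}$ there. By the three circles theorem,
$$\|H\|\le C\La^{C_1+C_4+2-\delta K}\quad\text{on the disc of radius }\sigma_1-\sigma_0-2\eps,$$
where $\delta>0$ does not depend on $K$. We now fix $K$ so large that the exponent is negative.

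For large $\La$ the matrix $1-G(s)$ is then invertible on this disc. Its inverse $(1+F_K)(1+H)^{-1}$ has norm $O(\La^{C_1})$. By analytic continuation of \eqref{RES2}, $R(s)$ is holomorphic on the disc and bounded by a power of $\La$. As $\lambda$ and $\La$ vary, these discs cover the part of the strip $\sigma_0+3\eps\le\Re s\le\sigma_1$ where $\Im s$ is large. Complex conjugation takes care of negative $\Im s$. The remaining compact region contains finitely many poles. This proves Theorem \ref{main4}. \qed

\section{Dynamical zeta functions: Proof of Theorem \ref{main1}}

We fix a metric satisfying Theorem \ref{main4} and Proposition \ref{FIRSTTERMS}. We first transfer the polynomial bound from $R$ to $Z$, and then improve it.

\subsection{Approximation by smooth forms}

Fix a large $t_0$ and a smooth function $\chi(t)$, equal to $0$ for $t\le t_0$ and to $1$ for $t\ge t_0+1$. Let $Z^\chi$ be $Z$ with the factor $\chi(\ell)$ inserted; the two differ by finitely many terms. For a smooth $2n$-form $\Theta$ on $Y\times Y$, put
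$$Z_\Theta(s)=\int_{Y\times(0,\infty)}\chi(t)e^{-st}\,\Phi^*\Theta .$$
If $\Theta=\phi'(v)\wedge\phi(v')$, then $\Phi^*\Theta=\pm dt\wedge\phi'\wedge\varphi_t^*\iota\phi$, where $\iota$ is contraction with the generator of the flow. So, apart from an integral over bounded times, $Z_\Theta$ is a matrix element of $R(s)$. Expand a general $\Theta$ in products of eigenforms. Theorem \ref{main4} then provides, for each $\eps$, a nonzero polynomial $p$ and an exponent $N_1$ such that $pZ_\Theta$ is holomorphic and
\begin{equation}\label{ZTHETA}
|p(s)Z_\Theta(s)|\le C(1+|s|)^{N_1}\|\Theta\|_{C^{N_1}}\qquad(\Re s\ge h/2+\eps).
\end{equation}

The next lemma is a quantitative form of the Lefschetz formula for the flow (cf.\ \cite{Gu}).

\begin{lem}\label{LEFSCHETZ}
For each series $Z$ in \eqref{ZDEF} and each $J$ there are smooth forms $\Theta_\delta$, for small $\delta>0$, with $\|\Theta_\delta\|_{C^j}\le C_j\delta^{-2n-j}$ and
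$$|Z_{\Theta_\delta}(s)-Z^\chi(s)|\le C\delta^J(1+|s|)^J\qquad(h+1\le\Re s\le h+2).$$
\end{lem}

\begin{proof}
In any dimension, let $\rho$ be a smooth compactly supported function of integral $1$ whose moments of orders $1,\dots,J-1$ vanish. Let $\rho_\delta$ be its rescaling to width $\delta$. We omit overall signs.

For $Z(s;x,y)$, take $\Theta_\delta=\rho_\delta(x')dx'\wedge\rho_\delta(y')dy'$ in charts of $M$ centred at the images of $x$ and $y$. By \eqref{ENDPOINTS}, $Z_{\Theta_\delta}$ is the average of $Z^\chi(s;x',y')$ against this kernel. By Taylor's formula and Lemma \ref{VAR}(i), the error for each $\gamma$ is
\begin{equation}\label{TAYLOR}
O\big(\delta^J(1+|s|)^Jd^Ce^{-(h+1)d}\big),\qquad d=d(x,\gamma y).
\end{equation}
This is summable over $\gamma$.

For $Z(s;a)$, take a finite partition of unity $\chi_i$ on $Y$, subordinate to small oriented charts $\kappa_i$. Let $G_i(v,v')=\kappa_i(v')-\kappa_i(v)\in\R^{2n-1}$, let $\alpha$ be the contact form, and put
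$$\Theta_\delta=\sum_i(\chi_ia\alpha)(v)\wedge G_i^*\big(\rho_\delta(z)\,dz\big).$$
We again use the endpoints as coordinates. We claim that $G_i(v_-,v_+)$ is a submersion, with a uniformly bounded right inverse, wherever $|G_i|$ is small and $d\ge t_0$.

Indeed, a variation of the endpoints is a Jacobi field $V$, and comparison gives
\begin{align*}
(V^\perp)'(0)&=-U_-V^\perp(0)+O(e^{-d/b}|V(d)|),\\
(V^\perp)'(d)&=U_+V^\perp(d)+O(e^{-d/b}|V(0)|).
\end{align*}
Here $U_\pm$ are the shape operators of geodesic spheres. They are symmetric, with spectrum in $[b^{-1},2b]$. If $v_-=v_+$, then up to a small error and a bounded change of coordinates, the differential of $G_i$ is
$$V\longmapsto\big(V(d)-V(0),\;U_+V^\perp(d)+U_-V^\perp(0)\big).$$
This map has a bounded right inverse because $U_++U_-\ge2/b$. Changing $v_+$ slightly perturbs it slightly, and the claim follows.

For each $i$ and $\gamma$, we may therefore write the corresponding term of $Z_{\Theta_\delta}$ as
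$$\int\rho_\delta(z)\Big(\int_{G_i=z}\chi(d)e^{-sd}\chi_ia\alpha\Big)dz .$$
By the claim and Lemma \ref{VAR}(i), the inner integral is a smooth function of $z$, and replacing it by its value at $z=0$ costs \eqref{TAYLOR}. The fibres over $z=0$ make up the set $\{(v,t):\varphi_tv=v\}$, which has one circle $c^\#\times\{\ell_c\}$ for each closed geodesic $c$. The orientation of this circle is given by the sign of $\det(I-P_c)$, where $P_c$ is the linearized Poincar\'e map. Since $M$ is orientable, so is the unstable bundle, and the sign is $(-1)^{n-1}$ for every $c$. Thus the values at $z=0$ add up to $Z^\chi(s;a)$.
\end{proof}

\subsection{Completion of Proof of Theorem \ref{main1}}

Apply the three lines theorem to
$$(1+s)^{-N_2}p(s)\big(Z_{\Theta_\delta}(s)-Z_{\Theta_{\delta/2}}(s)\big),$$
with $N_2$ large, on the strip $h/2+\eps\le\Re s\le h+2$. By \eqref{ZTHETA} this function is $O(\delta^{-2n-N_1})$ on the left edge. By Lemma \ref{LEFSCHETZ} it is $O(\delta^J)$ on the right edge. If $J$ is large, it is therefore $O(\delta)$ for $\Re s\ge h/2+2\eps$. Sum over $\delta=2^{-i}$. We find that $pZ$ is holomorphic for $\Re s>h/2+2\eps$, and that $Z(s)=O(|\Im s|^{N_2})$ there as $|\Im s|\to\infty$. The constants are controlled by finitely many derivatives of $a$, so the Laurent coefficients are distributions. They are invariant because $Z(s;\XX a)=0$.

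It remains to reduce the exponent $N_2$. Let $\lambda\in[\La/4,\La/2]$, and consider
$$Z(s)-\sum_{T\le K\log\La}Z_T(s)$$
on discs centred at $h+3+i\lambda$. On the disc of radius $1$ it is $O(\La^{-K})$. On the disc of radius $h/2+3-3\eps$ it is $O(\La^{N_2})$, by the bound just proved and Proposition \ref{FIRSTTERMS}. If $K$ is large, the three circles theorem shows that it is $O(1)$ on the disc of radius $h/2+3-4\eps$. A second use of Proposition \ref{FIRSTTERMS} gives $Z(s)=O(\La^\eps)$ on that disc. Negative $\Im s$ is handled by conjugation, and $Z$ is bounded for $\Re s\ge h+1$. Since $\eps$ is arbitrary, Theorem \ref{main1} follows. \qed

\section{Proof of Theorem \ref{main2}}

By linearity we may assume $a\ge0$. In both cases $Z(s)=\int e^{-st}\,d\Psi(t)$, where $\Psi$ is the nondecreasing function that we want to estimate.

Let $\rho\ge0$ be smooth, supported in $[-1,1]$, and of integral $1$. Put $\tilde\rho(s)=\int\rho(t)e^{-st}dt$ and $\delta=e^{-hT}$. For $|T'-T|\le1$,
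$$(\Psi*\rho_\delta)(T')=\frac1{2\pi i}\int_{\Re s=h+1}Z(s)\,\tilde\rho(\delta s)\,e^{sT'}\,\frac{ds}s .$$
Move the contour to a line $\Re s=\sigma$ free of poles, with $h/2<\sigma<h/2+\eps/2$. On this line $Z(s)=O(|s|^{\eps'})$ for every $\eps'>0$, and $\tilde\rho$ decays rapidly. So the new integral is $O(\delta^{-\eps'}e^{\sigma T})$, which is $O(e^{(h/2+\eps)T})$ for small $\eps'$.

Take $T'=T\pm\delta$. Replacing $\tilde\rho(\delta s)e^{sT'}$ by $e^{sT}$ changes the finitely many residues by $O(\delta e^{hT}T^C)=O(T^C)$. Since
$$(\Psi*\rho_\delta)(T-\delta)\le\Psi(T)\le(\Psi*\rho_\delta)(T+\delta),$$
we obtain (ii) for every $\eps$ such that the line $\Re s=h/2+\eps$ carries no multiple pole. For the remaining countably many $\eps$, the poles on that line are to be included in the sum.

For (i), take $a=1$. The function $\zeta$ is meromorphic, so the poles of $Z(s;1)$ are simple, with residues $m_j$. The geodesics which are not primitive contribute $O(T^2e^{hT/2})$ to $\Psi(T)$. Partial summation removes the weight $\ell_{c^\#}$ and gives (i). \qed

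\section{Proof of Theorem \ref{main3}}

We show that the upper bound of Proposition \ref{FIRSTTERMS} is attained.

\begin{prop}\label{LOWER}
For almost every negatively curved metric, all $K,\eps>0$ and all large $\La$, there is $\lambda\in[\La^{0.99},\La]$ such that
$$|Z_T(i\lambda;1)|\ge e^{(h/2-\eps)T},\qquad T=\lfloor K\log\La\rfloor .$$
\end{prop}

\begin{proof}
We use the setting of \S\ref{SHORT} without ends, with $\eta<\eps$ and with $\eta K,\theta\le10^{-4}$. Let $f_c=w(\ell_c-T)\ell_{c^\#}/T$. These amplitudes are admissible and nonnegative.

Choose a nonzero even function $k_0\in C_c^\infty(-1,1)$ with $k_0\ge0$ and $\widehat{k_0}\ge0$. Let $k_1(\lambda)=\La^{-1}k_0(\lambda/\La)$ for $\lambda\ge\La^{0.99}$, and $k_1=0$ otherwise. Then
$$\kcal(t):=\int k_1(\lambda)e^{-i\lambda t}d\lambda\quad\text{satisfies}\quad\Re\kcal(t)=\tfrac12\widehat{k_0}(\La t)+O(\La^{-0.01}).$$
We have
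$$I:=T^{-2}\int k_1(\lambda)|Z_T(i\lambda;1)|^2d\lambda=\sum_{c,c'}f_cf_{c'}\kcal(\ell_c-\ell_{c'})=I_1+I_2,$$
where $I_1$ is the sum over linked pairs and $I_2$ is the rest. Being linked is symmetric, and each class is linked to itself. By positivity and Lemma \ref{COUNT},
\begin{equation}\label{IONE}
I_1\ge\tfrac12\widehat{k_0}(0)\sum_cf_c^2-C\La^{\theta-0.01}\nu_T .
\end{equation}

To bound $I_2$, first let $c,c'$ be not linked. Then
$$\E'|\kcal(\ell_c-\ell_{c'})|^2=\iint k_1(\lambda)k_1(\lambda')\,\E'e^{-i(\lambda-\lambda')(\ell_c-\ell_{c'})}d\lambda\,d\lambda'=O(\La^{-0.01}),$$
because Lemma \ref{DEPHASE} applies when $|\lambda-\lambda'|\ge\La^{0.99}$.

Now expand $\E'|I_2|^2$ as a sum over two pairs $(c_1,c_1')$ and $(c_2,c_2')$, neither of them linked. The terms for which the $2$-tuples $(c_1,c_2')$ and $(c_1',c_2)$ are not linked contribute $O(\La^{-1})$ in total, by Lemma \ref{DEPHASE} with $J$ large. By Lemma \ref{COUNT} there are at most $\nu_T^2\La^{2\theta}$ other terms. Each of them is bounded by $C\,\E'|\kcal(\ell_{c_1}-\ell_{c_1'})|=O(\La^{-0.005})$. By Chebyshev's inequality, $|I_2|\le\nu_T\La^{-0.001}$ except with $\E'$-probability $O(\La^{-0.002})$.

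Together with \eqref{IONE}, this shows that for almost every $u\in\bcal$ and all large $\La$,
$$I\ge\tfrac12\widehat{k_0}(0)\sum_cf_c^2-2\nu_T\La^{-0.001}.$$
By Margulis' theorem, $\sum_cf_c^2\ge e^{(h-\eta)T}$ for large $T$, and $e^{(h-\eta)T}\ge\nu_T\La^{-3\eta K}/C$. The first term therefore dominates, and $I\ge e^{(h-\eta)T}/C$. Since $\int k_1=O(1)$, the proposition follows.
\end{proof}

Suppose now that an expansion as in Theorem \ref{main3} holds, with $0\le\vartheta<h/2$. Insert it in $Z_T(i\lambda;1)=\int w(t-T)e^{-i\lambda t}d\Psi(t)$, with $T$ and $\lambda$ as in Proposition \ref{LOWER}. The main terms are smooth, so repeated integration by parts shows that they contribute $O(\La^{-\infty})$. After one integration by parts, the error term contributes
$$O(\La e^{\vartheta T})=O\big(e^{(\vartheta+1/K)T}\big).$$
This contradicts Proposition \ref{LOWER} as soon as $\vartheta+1/K<h/2-\eps$. The proof of Theorem \ref{main3} is complete. \qed

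\end{document}
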